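# Licci ideals of every codimension are classified by pairs of partitions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Guerrieri, Ni and Weyman parametrized the Herzog classes of licci ideals of codimension three, in characteristic zero, by pairs of partitions. They conjectured that the same holds in every codimension. We prove this classification in every codimension and every characteristic. The partitions are the shapes of canonical filtrations on the generators of the ideal and of its canonical module. These filtrations exist over any Noetherian local ring, and each class has one explicit generic model over $\mathbb Z$. We also prove their conjecture on sums of linked ideals and obtain a linear identity for the graded Betti numbers of a licci ideal.

## 1. Introduction

Fix $c\ge2$. Throughout, $(R,\mathfrak m,\Bbbk)$ is a Noetherian local ring of depth at least $c$. Write $\overline M=M/\mathfrak mM$ and $\omega_I=\operatorname{Ext}^c_R(R/I,R)$. The unit ideal has infinite grade.

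A *link* $I\sim_{\mathfrak a}J$ means that $\mathfrak a\subseteq\mathfrak m$ is generated by a regular sequence of length $c$, with $J=\mathfrak a:I$ and $I=\mathfrak a:J$. We allow the link $\mathfrak a\sim_{\mathfrak a}R$. Let $\mathcal L(R)$ be the set of ideals joined to $R$ by a finite chain of links. Its proper members are the *licci* ideals of grade $c$.

A *deformation* of $(R,I)$ is a Noetherian local ring $S$ with an ideal $\tilde I$ and a surjection $S\to R$, such that $\tilde IR=I$ and the kernel is generated by a sequence regular on $S$ and on $S/\tilde I$. Two licci ideals in power series rings over a field are in the same *Herzog class* if they have a common deformation. This notion comes from the work of Buchweitz [Bu] and Herzog [He].

### The graph of decorations

Pad partitions with zeros. Given a pair $(\lambda;\mu)$, choose $c$ entries $\lambda'_1,\dots,\lambda'_c$ of $\lambda$, zeros allowed. Let $\lambda''$ consist of the remaining entries. The corresponding *combinatorial link* is
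$$
\bigl(\operatorname{sort}(\lambda'_1+p,\dots,\lambda'_c+p,\mu_1,\mu_2,\dots);\ \lambda''\bigr),\qquad p=|\lambda''|-|\mu|. \tag{1}
$$
The pairs reachable from $((1);\varnothing)$ are called *decorations*. They are the vertices of the graph $\mathrm{Licci}_c$ of [GNW2, §8], whose edges are given by (1). We discard the loop at $((1);\varnothing)$, which records the degenerate equality $R=R:R$.

### Previous results

For $c=2$, the Herzog classes are given by the Hilbert–Burch theorem. For $c=3$ in characteristic zero, Guerrieri, Ni and Weyman proved that Herzog classes correspond to decorations [GNW1] and that direct links correspond to edges [GNW2, Theorems 3.1 and 3.2]. Gondi [Gon] computed these classes for zero-dimensional monomial ideals.

The proofs in [GNW1, GNW2] use the generic ring for free resolutions of length three, which has no known counterpart in arbitrary codimension. For $c\ge4$ the classification is Conjecture 8.2(3) of [GNW2]. To my knowledge, only special families have been classified there, such as six-generated Gorenstein ideals of codimension four [CGNW] and Koszul licci ideals [MMM]. It was not known that a licci ideal has a well-defined decoration [GNW2, Remark 8.4].

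### New results

A *weighting* of a finite-dimensional vector space $X$ is an exhaustive filtration $0=X_0\subseteq X_1\subseteq\cdots$. We identify it with the function $w(x)=\min\{m:x\in X_m\}$. Its *shape* is the partition with $\dim X_m/X_{m-1}$ parts equal to $m$, and $|w|$ is the size of the shape. A subspace and the quotient by it inherit weightings, whose shapes together make up the shape of $w$.

A link $I\sim_{\mathfrak a}J$ gives isomorphisms $\omega_I\cong J/\mathfrak a$ and $\omega_J\cong I/\mathfrak a$, canonical up to units. Let $(w,u)$ be weightings of $(\overline I,\overline\omega_I)$, and let $(w^*,u^*)$ be weightings of $(\overline J,\overline\omega_J)$. Call these pairs *compatible* if $u$ is the quotient of $w^*$, $u^*$ is the quotient of $w$, and
$$
w(x)-|u|=w^*(x)-|u^*|\qquad\text{for all }x\in\mathfrak a\setminus\mathfrak m\mathfrak a. \tag{2}
$$

**Theorem A.** *There is a unique assignment of weightings $(w_I,u_I)$ of $(\overline I,\overline\omega_I)$ to all $I\in\mathcal L(R)$ that is compatible along every link and has $w_R(1)=1$. It has the following properties.*

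1. *The pair of shapes $\mathcal S(I)=(\lambda;\mu)$ is a decoration. In particular, the numbers of parts of $\lambda$ and $\mu$ are the minimal numbers of generators of $I$ and $\omega_I$.*
2. *If $I\sim_{\mathfrak a}J$, then $\mathcal S(J)$ is given by (1), where $\lambda'$ is the shape of $w_I$ on the image of $\mathfrak a$ in $\overline I$, padded to length $c$.*
3. *Every neighbor of $\mathcal S(I)$ in $\mathrm{Licci}_c$ is the decoration of an ideal directly linked to $I$. Hence every decoration occurs in $R$.*

**Theorem B.**

1. *For each decoration $\nu$ there is an explicit ideal $I_\nu\subseteq\mathbb Z[T_1,\dots,T_\ell]$ with the following property. For every $R$, an ideal $I\subset R$ of grade $c$ is licci with decoration $\nu$ if and only if it is obtained from $I_\nu$ by substituting elements of $\mathfrak m$ for the variables.*
2. *Let $R\to S$ be a local homomorphism of Noetherian local rings. Let $I\subset R$ be perfect of grade $c$, with $\operatorname{grade}IS\ge c$. Then $I$ is licci if and only if $IS$ is, and in that case $\mathcal S(I)=\mathcal S(IS)$.*
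3. *Two licci ideals of grade $c$, lying in the same ring $R$ or in two power series rings over the same field, have a common deformation if and only if they have the same decoration.*

*Consequently, over any field, $\mathrm{Licci}_c$ is the graph whose vertices are the Herzog classes of codimension $c$ and the unit ideal, and whose edges are direct links.*

This proves part (3) of [GNW2, Conjecture 8.2] and the linkage formula predicted by part (4). It also extends the case $c=3$ to positive and mixed characteristic. Parts (1) and (2) of that conjecture ask for higher structure maps for all perfect ideals. We construct such maps only for licci ideals, which is all the classification needs.

Write $\kappa(I)=|\mu|$. The *deviation* of $I$ is its minimal number of generators minus $c$, and its *type* is $\dim\overline\omega_I$.

**Theorem C.**

1. *Let $d\ge0$ and $t\ge1$. Over any field, there are finitely many Herzog classes of codimension $c$, deviation at most $d$ and type at most $t$ if and only if $\frac1{c-1}+\frac1{d+1}+\frac1{t+1}>1$.*
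2. *Let $I,J$ be directly linked licci ideals of grade $c$ with $\operatorname{grade}(I+J)\ge c+1$ and $k=\kappa(I)\le\kappa(J)$. If $\mathcal S(I)=(\lambda;\mu)$, then $I+J$ is licci of grade $c+1$ with decoration $(\operatorname{sort}(\lambda,\mu);(k))$.*
3. *Let $I$ be a homogeneous ideal in a polynomial ring over a field, licci at the origin with decoration $(\lambda;\mu)$. Its generator degrees $a_i$ and the last shifts $b_j$ in its minimal resolution can be ordered so that*
$$\sum_i\lambda_ia_i=\sum_j\mu_jb_j .$$

Part 2 is [GNW2, Conjecture 8.18]. That $I+J$ is licci is a theorem of Ulrich [Ul], which the proof recovers. Since $|\lambda|=(c-1)|\mu|+1$, part 3 refines the Huneke–Ulrich inequality $\max b_j>(c-1)\min a_i$ [HU, Corollary 5.13]. For example, if all $a_i=a$ and all $b_j=b$, then $b-(c-1)a$ must be a positive divisor of $a$.

**Method and credit.** The Kac–Moody representation used below, the Schubert cell models, and the idea that linkage exchanges two arms of a diagram are due to Guerrieri, Ni and Weyman [GNW1, GNW2]; see also [FNTW]. Generic links, and the study of the licci property under deformation, go back to Huneke and Ulrich [HU].

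Two arguments replace the generic ring. First, one quadratic relation and an induction show that suitable vectors in the representation define licci ideals (Proposition 3.2). Second, the filtrations defined by such a vector can be reconstructed from the links that simplify it (Lemma 4.2). They therefore depend only on the ideal.

## 2. Preliminaries

### 2.1. Standard facts on linkage

**(L1)** [PS, Gol] Let $I$ be perfect of grade $c$, or $I=R$. Let $\mathfrak a\subseteq I\cap\mathfrak m$ be generated by a regular sequence of length $c$. Then $J=\mathfrak a:I$ is perfect of grade $c$ or equals $R$, and $I=\mathfrak a:J$. The natural map $\omega_I\to\omega_{\mathfrak a}\cong R/\mathfrak a$ is injective with image $J/\mathfrak a$.

**(L2)** Let $f=\sum f_ie_i\in R^n$, and suppose $I=(f_1,\dots,f_n)$ has grade at least $c$. The augmentation of the Koszul complex induces an isomorphism
$$\omega_I\cong H^c(\textstyle\bigwedge^\bullet R^n,\ f\wedge-),$$
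because all Koszul homology modules have grade at least $c$. This isomorphism is natural for linear maps of $R^n$. So it is unaffected by changing basis or appending zero generators.

Suppose $f_1,\dots,f_c$ is a regular sequence generating $\mathfrak a$. By naturality, $\omega_I\to R/\mathfrak a$ sends the class of a cocycle $\gamma$ to its coefficient $\gamma^{[c]}$ at $e_1\wedge\dots\wedge e_c$.

**(L3)** Let $R\to S$ be local, let $I$ be perfect of grade $c$, and suppose $\operatorname{grade}IS\ge c$. By the acyclicity lemma, the minimal resolution of $R/I$ remains a minimal resolution over $S$. Hence $\operatorname{Tor}^R_{>0}(R/I,S)=0$, and minimal generators of $I$ remain minimal generators of $IS$. If $\mathfrak a\subseteq I$ is generated by $c$ elements forming a regular sequence on both rings, then $(\mathfrak a:I)S=\mathfrak aS:IS$ by (L1).

**(L4)** If $\mathfrak b\subseteq\mathfrak m$ has grade at least $c$ and $f_1,\dots,f_c\in\mathfrak m$, there is a regular sequence with $a_i\in f_i+\mathfrak b$. If $R\to S$ is local and $\operatorname{grade}\mathfrak bS\ge c$, it can be chosen regular on $S$ too. Indeed, a coset of $\mathfrak b$ is not covered by finitely many primes none of which contains $\mathfrak b$ [Kap, Theorem 124], so the $a_i$ can be chosen successively.

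### 2.2. The representation

Consider the simply laced diagram consisting of the *long chain*
$$1-2-\cdots-(c-1)-y_1-y_2-\cdots$$
and a second chain $z_1-z_2-\cdots$, with $z_1$ joined to $c-1$. Let $\Gamma_{d,t}$ be the finite subdiagram ending at $y_d$ and $z_t$. Every computation takes place in some $\Gamma_{d,t}$; objects attached to the infinite diagram are unions over $d$ and $t$.

Let $\mathfrak g$ be the Kac–Moody algebra over $\mathbb Q$, with Chevalley generators $X_{\pm i}$, simple roots $\alpha_i$ and Weyl group $W$. Let $\Lambda$ be the fundamental weight of node $1$. Let $V_{\mathbb Q}$ be the irreducible module with highest weight $\Lambda$ and highest weight vector $v_0$. We use the following standard facts; see [Kac], and [Ja, II.1] for integral forms.

* The divided powers $X_{\pm i}^{(m)}$ generate from $v_0$ a lattice $V$, which is the direct sum of its weight spaces. The operators $x_{\pm i}(r)=\sum_m r^mX_{\pm i}^{(m)}$ act on $V_R=V\otimes R$. Let $E(R)$ be the group they generate.
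* For a subdiagram whose components are finite chains, these operators define an action of the corresponding product of groups $SL_n(R)$, functorially in $R$. As $R$ is local, this action is through $E(R)$.
* The element $\dot s_i=x_i(1)x_{-i}(-1)x_i(1)$ maps $V_\eta$ onto $V_{s_i\eta}$. For an *extremal* weight $\nu\in W\Lambda$, we therefore have $V_\nu=\mathbb Zv_\nu$.
* If $\nu$ is extremal and $m=\langle\nu,\alpha_i^\vee\rangle\ge0$, the weights of $V$ in $\nu+\mathbb Z\alpha_i$ are $\nu,\dots,\nu-m\alpha_i$. Thus $x_i(r)v_\nu=v_\nu$. Also $X_i^{(m)}v_{s_i\nu}=\pm v_\nu$.

Exchanging $y_j$ with $z_j$ for all $j$ induces an involution $\chi$ of $V$ and of its weights. It fixes $v_0$ and normalizes $E(R)$.

For a weight $\eta=\Lambda-\sum n_i\alpha_i$, define its *height* to be $\sum n_i$ and its *level* to be $k=n_{z_1}$. With the convention $n_0=1$, set
$$
\lambda_i=n_{i-1}-n_i+k\ \ (i<c),\quad \lambda_c=n_{c-1}-n_{y_1},\quad \lambda_{c+j}=n_{y_j}-n_{y_{j+1}},\quad \mu_j=n_{z_j}-n_{z_{j+1}}.
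$$
These sequences determine $\eta$, and we write $\eta=(\lambda;\mu)$. We have $|\mu|=k$ and $|\lambda|=(c-1)k+1$. If $\varepsilon_i$ denotes the $i$th unit sequence, then $\Lambda=(\varepsilon_1;0)$.

The pairing of $\eta$ with the $i$th coroot of the long chain is $\lambda_i-\lambda_{i+1}$. Its pairing with $\alpha_{z_{j+1}}^\vee$ is $\mu_j-\mu_{j+1}$. The corresponding reflections transpose these entries. Moreover,
$$
\langle\eta,\alpha_{z_1}^\vee\rangle=\sum_{i\ge c}\lambda_i-k-\mu_1, \tag{3}
$$
$$
\chi\eta=(\lambda_1+p,\dots,\lambda_c+p,\mu_1,\mu_2,\dots;\ \lambda_{c+1},\lambda_{c+2},\dots),\qquad p=\sum_{i>c}\lambda_i-k. \tag{4}
$$

All entries of a weight are nonnegative: permuting a negative entry beyond all other nonzero entries would make some $n_i$ negative. Let $\eta^+$ be obtained by sorting both sequences into nonincreasing order. Since $s_{z_j}=\chi s_{y_j}\chi$, formula (4) shows that the decorations are exactly the sorted extremal weights.

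**Lemma 2.1.** *If $\nu\ne\Lambda$ is a decoration, then $(\chi\nu)^+$ has smaller height than $\nu$.*

*Proof.* The only dominant weight in $W\Lambda$ is $\Lambda$. Since $\nu$ is sorted, it must pair negatively with $\alpha_{z_1}^\vee$. So $\chi\nu$ pairs negatively with $\alpha_{y_1}^\vee$ and is not sorted. Sorting strictly lowers its height, while $\chi$ preserves height. ∎

Let $V^k$ be the level $k$ part of $V$. Let $F=\bigoplus\mathbb Ze_i$ and $H=\bigoplus\mathbb Zh_j$ be the standard representations for the long chain and for the chain $z_2,z_3,\dots$.

**Lemma 2.2.** *There are equivariant identifications $V^0=F$ and $V^1=\bigwedge^cF\otimes H$. For $v\in E(R)v_0$, write its components of levels $0$ and $1$ as $f(v)=\sum f_i(v)e_i$ and $\sum\gamma_j(v)\otimes h_j$. Then*
$$
f(v)\wedge\gamma_j(v)=0, \tag{5}
$$
$$
f_i(\chi v)=\pm f_i(v)\quad(i\le c),\qquad f_{c+j}(\chi v)=\pm\gamma_j(v)^{[c]}. \tag{6}
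$$

*Proof.* First work over $\mathbb Q$ in a large finite subdiagram. Put $\mathfrak l=\mathfrak{sl}(F)\times\mathfrak{sl}(H)$. The part $\mathfrak g^1$ of $\mathfrak g$ that raises the level by one is generated under $\mathfrak l$ by the highest weight vector $X_{-z_1}$. Hence $\mathfrak g^1\cong\bigwedge^{c-1}F\otimes H$. By the PBW theorem, every highest weight module $M$, graded by level, satisfies $M^1=\mathfrak g^1M^0$.

Clearly $V^0=F$. By Pieri's rule, $V^1$ is a quotient of $(\bigwedge^cF\oplus S_{2,1^{c-2}}F)\otimes H$. The second summand does not occur, since $\Lambda-\alpha_{z_1}$ is not a weight. The first does, since
$$\chi(\varepsilon_{c+j};0)=(\varepsilon_1+\dots+\varepsilon_c;\varepsilon_j).$$
In each of $V^0$ and $V^1$, signed permutation matrices permute the rank one weight spaces transitively. So the identifications can be scaled to hold over $\mathbb Z$. Formula (6) now follows from (4).

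For a fixed word in the $x_{\pm i}(r)$, equation (5) is an identity between integer polynomials in the parameters $r$. It suffices to prove it over $\mathbb Q$. There $v\otimes v$ lies in the submodule $M\subseteq V_{\mathbb Q}\otimes V_{\mathbb Q}$ generated by $v_0\otimes v_0$. We have $M^0=S^2F$, so $M^1$ is a quotient of $\bigwedge^{c-1}F\otimes S^2F\otimes H$. By Pieri's rule, this contains no copy of $\bigwedge^{c+1}F\otimes H$. Therefore the equivariant map
$$M^1\longrightarrow V^0\otimes V^1\xrightarrow{\ \wedge\ }\textstyle\bigwedge^{c+1}F\otimes H$$
is zero. Apply it to the level one component of $v\otimes v$. ∎

## 3. Frames

For $v\in E(R)v_0$, let $I(v)$ be the ideal generated by the $f_i(v)$.

**Definition.** A *frame of weight* $\nu\in W\Lambda$ is a vector $v\in E(R)v_0$ such that $\overline v\in\Bbbk^\times v_\nu$ and $\operatorname{grade}I(v)\ge c$. We call it a frame of $I(v)$. It is *sorted* if $\nu=\nu^+$.

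Note that $I(v)=R$ exactly when $\nu$ has level zero. By (5) and (L2), each $\gamma_j(v)$ defines an element of $\omega_{I(v)}$. Write $\overline\gamma_j$ for its image in $\overline\omega_{I(v)}$, and $\overline f_i$ for the image of $f_i(v)$ in $\overline{I(v)}$.

The following *moves* send a frame to a frame of the same ideal.

* **(M1)** Apply a signed permutation matrix in $SL(F)$ or $SL(H)$. This permutes the entries of the weight.
* **(M2)** Apply $g\in SL_n(R)$, acting through the long chain, with $g\equiv1\pmod{\mathfrak m}$.
* **(M3)** If the frame is sorted, apply an upper unitriangular $g\in SL_n(R)$.

Moves (M2) and (M3) preserve the weight. For (M3), this holds because $g$ is a product of elements $x_i(r)$ that fix $v_\nu$. By (L2), the classes of the $\gamma_j$ in $\omega_{I(v)}$ are unchanged by all moves, apart from the signed permutations of $H$.

**Lemma 3.1.** *Let $v$ be a frame of $I$.*

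*(a) If $f_1,\dots,f_c\in\mathfrak m$, a move (M2) makes them a regular sequence.*

*(b) Suppose $v$ is sorted and $\mathfrak a\subseteq I$ is generated by $c$ elements. Then there is a frame $g'\pi gv$ whose first $c$ coordinates $f_i$ generate $\mathfrak a$. Here $g,g'$ are upper unitriangular, $g'\equiv1\pmod{\mathfrak m}$, and $\pi$ is a signed permutation that moves some indices $i_1<\dots<i_c$ to the front and keeps the others in order.*

*Proof.* (a) Apply (L4) with $\mathfrak b=\mathfrak mI$. The resulting change of generators is given by a matrix congruent to $1$. Rescale a later coordinate to make its determinant $1$.

(b) Write the generators of $\mathfrak a$ as $\xi f$, where $\xi$ is a $c\times n$ matrix. Enlarge $n$ to include $c$ further indices with $f_i=0$. Using those columns, we may assume that $\overline\xi$ has rank $c$. After changing generators of $\mathfrak a$, we may assume that $\overline\xi$ is in row echelon form, with pivots equal to $1$ in columns $i_1<\dots<i_c$.

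Choose an upper unitriangular $g$ whose row $i_l$ is congruent to row $l$ of $\xi$. Choose $\pi\in SL_n(\mathbb Z)$ as in the statement, with any signs. Then $\xi(\pi g)^{-1}=(P\ \ Q)$, where $P$ is an invertible $c\times c$ matrix and $Q\equiv0$. Put
$$g'=\begin{pmatrix}1&P^{-1}Q\\0&1\end{pmatrix}.$$
The first $c$ rows of $g'\pi g$ are $P^{-1}\xi$. ∎

**Proposition 3.2.** *Let $v$ be a frame of $I$, of weight $\nu=(\lambda;\mu)$.*

*(a) $I\in\mathcal L(R)$.*

*(b) The $\overline f_i$ with $\lambda_i>0$ form a basis of $\overline I$, and the other $\overline f_i$ vanish. The $\overline\gamma_j$ with $\mu_j>0$ form a basis of $\overline\omega_I$, and the other $\overline\gamma_j$ vanish.*

*(c) If $f_1,\dots,f_c$ is a regular sequence generating $\mathfrak a$, then $\chi v$ is a frame and $I\sim_{\mathfrak a}I(\chi v)$.*

*Proof.* For any given frame, (a) and (b) imply (c). Indeed, the $\gamma_j$ generate $\omega_I$ by Nakayama's lemma. So (L1), (L2) and (6) give $\mathfrak a:I=I(\chi v)$.

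We prove (a) and (b) by induction on the height of $\nu^+$. They are unaffected by (M1) and (M2), so assume $\nu$ is sorted. If $\nu=\Lambda$, then $I=R$ and both are clear.

Otherwise $I\subseteq\mathfrak m$. By Lemma 3.1(a), we may assume that $f_1,\dots,f_c$ is a regular sequence generating an ideal $\mathfrak a$. The ideal $J=I(\chi v)$ contains $\mathfrak a$, so $\chi v$ is a frame. By Lemma 2.1 and induction, (a), (b) and (c) hold for $\chi v$. Thus $J\in\mathcal L(R)$ and $J\sim_{\mathfrak a}I$, which proves (a).

The isomorphism $\omega_I\cong J/\mathfrak a$ sends $\gamma_j(v)$ to $\pm f_{c+j}(\chi v)$. By (4) and statement (b) for $\chi v$, this proves the assertion about the $\overline\gamma_j$. In the same way, $\omega_J\cong I/\mathfrak a$ gives the following statement, where $A=\langle\overline f_1,\dots,\overline f_c\rangle$.

> $(*)$ In $\overline I/A$, the $\overline f_i$ with $i>c$ and $\lambda_i>0$ form a basis, and those with $i>c$ and $\lambda_i=0$ vanish.

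Suppose first that $\lambda_{c+1}=0$. Then $\chi\nu$ has level zero, so $J=R$ and $I=\mathfrak a$. Since $\nu$ is sorted and has positive level, $\nu=((1^c);(1))$. Thus $\gamma_1^{[c]}$ is a unit and all other coefficients of $\gamma_1$ lie in $\mathfrak m$. For $i>c$, the coefficient of $e_1\wedge\dots\wedge e_c\wedge e_i$ in (5) gives $f_i\in\mathfrak m\mathfrak a$. This proves (b) in this case.

Now suppose $\lambda_{c+1}>0$. Let $x$ be either $0$ or an $\overline f_i$ with $\lambda_i=0$. By $(*)$, $x\in A$. It remains to show that every expression $x=\sum_{l\le c}b_l\overline f_l$ has all $b_l=0$.

Fix $l\le c$. Use (M3) to replace $f_l$ by $f_l+f_{c+1}$, and then (M2) to restore regularity. The new frame has the same weight, so $(*)$ holds for it, with a new subspace $A'$. Hence $x\in A'$ and $\overline f_{c+1}\notin A'$. But $x+b_l\overline f_{c+1}\in A'$ by construction. So $b_l=0$. ∎

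The proof also shows that $\lambda_c>0$ for every decoration other than $\Lambda$.

## 4. Proof of Theorem A

By Proposition 3.2(b), a frame $v$ of weight $(\lambda;\mu)$ defines weightings $(w_v,u_v)$ through the filtrations
$$\overline I_m=\langle\overline f_i:\lambda_i\le m\rangle,\qquad(\overline\omega_I)_m=\langle\overline\gamma_j:\mu_j\le m\rangle .$$
Their pair of shapes is $(\lambda;\mu)^+$. All three moves preserve these weightings. For (M3), note that it adds to $f_i$ only multiples of $f_j$ with $\lambda_j\le\lambda_i$.

Suppose $v$ is sorted and $I\ne R$, and put $C=\langle\overline f_i:i>c\rangle$. This subspace has codimension $c$ in $\overline I$. Call a link $I\sim_{\mathfrak a}J$ *descending for $v$* if the image of $\mathfrak a$ in $\overline I$ is a complement of $C$. By (L4) and (L1), every complement of $C$ arises from a descending link.

**Lemma 4.1.** *Let $v$ be a frame of $I$ and let $I\sim_{\mathfrak a}J$. Then $J$ has a frame whose weightings are compatible with those of $v$. Its sorted weight is given by (1), where $\lambda'$ is the shape of $w_v$ on the image of $\mathfrak a$. If $v$ is sorted of weight $\nu$ and the link is descending for $v$, this frame can be taken of weight $\chi\nu$.*

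*Proof.* After sorting and applying Lemma 3.1(b), we may assume $\mathfrak a=(f_1,\dots,f_c)$. These moves do not change the weightings. For a descending link, the first $c$ columns of $\overline\xi$ are independent, so no permutation is needed.

By Proposition 3.2(c), $\chi v$ is a frame of $J$. The formula for its weight and the two quotient conditions follow from (4) and (6). Let $x=\sum_{i\le c}b_if_i\notin\mathfrak m\mathfrak a$. Proposition 3.2(b) gives
$$w_v(x)=\max\{\lambda_i:b_i\notin\mathfrak m\},\qquad w_{\chi v}(x)=\max\{\lambda_i+p:b_i\notin\mathfrak m\}.$$
Since $p=|u_{\chi v}|-|u_v|$, this is (2). ∎

The vector $v_0$ is a frame of $R$. Lemma 4.1 therefore shows that **every member of $\mathcal L(R)$ has a frame**.

**Lemma 4.2.** *Let $v$ be a sorted frame of a proper ideal $I$, with weightings $(w,u)$. Let $(w',u')$ be any weightings of $(\overline I,\overline\omega_I)$. Suppose that, for each link $I\sim_{\mathfrak a}J$ descending for $v$, some pair of weightings for $J$ is compatible with both $(w,u)$ and $(w',u')$. Then $(w,u)=(w',u')$.*

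*Proof.* Both $u$ and $u'$ are the quotient of one weighting of $\overline J$, so $u=u'$. For every complement $A$ of $C$, compatibility then shows that $w$ and $w'$ agree on $A$ and induce the same weighting on $\overline I/A$. In particular, they have the same shape.

Every vector outside $C$ lies in some complement. So $w=w'$ outside $C$.

Let $x\in C$, and fix a complement $A$. Every element of $x+A$ other than $x$ lies outside $C$, so its $w$-value is at least $\lambda_c\ge w(x)$. Therefore
$$w(x)=\min w(x+A)=\min w'(x+A)\le w'(x).$$
Hence $w\le w'$ everywhere, and each step of the filtration $w'$ is contained in the corresponding step of $w$. The shapes are equal, so the filtrations are equal. ∎

We claim that all frames of an ideal $I$ define the same weightings. We argue by induction on the height of the weight of one sorted frame $v$ of $I$.

If $I=R$, every frame has level zero and gives $w(1)=1$. Otherwise let $v'$ be any other frame of $I$, and let $I\sim_{\mathfrak a}J$ be descending for $v$. By Lemmas 4.1 and 2.1, $J$ has a sorted frame of smaller height. By induction, all frames of $J$ give the same weightings. Lemma 4.1, applied to $v$ and to $v'$, shows that these weightings are compatible with those of both frames. Lemma 4.2 proves the claim.

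Define $(w_I,u_I)$ using any frame of $I$. Compatibility and properties 1 and 2 follow from Lemma 4.1. Any other compatible assignment with $w_R(1)=1$ agrees with this one, by the same induction and Lemma 4.2.

For property 3, permute a frame of $I$ so that the chosen entries $\lambda'$ come first. Then $f_1,\dots,f_c\in\mathfrak m$, since we discarded the loop at the unit ideal. Apply Lemma 3.1(a) and Proposition 3.2(c). The graph is connected by definition, so every decoration occurs. ∎

## 5. Proof of Theorem B

### 5.1. Generic models

For an extremal weight $\nu$, choose a shortest expression $\nu=s_{i_1}\cdots s_{i_\ell}\Lambda$. Define
$$
v_\nu(T)=x_{i_1}(T_1)\dot s_{i_1}\cdots x_{i_\ell}(T_\ell)\dot s_{i_\ell}\,v_0,\qquad I_\nu=I(v_\nu(T))\subseteq\mathbb Z[T].
$$
This is the usual parametrization of a Schubert cell. For $c=3$, these are integral forms of the models in [GNW1].

If $\tau_1,\dots,\tau_\ell\in\mathfrak m$, then $v_\nu(\tau)\equiv\pm v_\nu$. So $v_\nu(\tau)$ is a frame of weight $\nu$ whenever its ideal has grade at least $c$. This proves the "if" direction of B(1).

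For the converse, put $Z_\nu=\{v_\nu(\tau):\tau\in R^\ell\}$. Let $U$ be the group generated by all $x_i(r)$, and let $Y_i=x_i(R)\dot s_i$.

**Lemma 5.1.**

*(a) The set $Z_\nu$ does not depend on the chosen expression. Also $UZ_\nu=Z_\nu$ and $\chi Z_\nu=Z_{\chi\nu}$.*

*(b) If $\langle\nu,\alpha_i^\vee\rangle\ge0$, then $\dot s_iZ_\nu\subseteq Z_{s_i\nu}$.*

*(c) If $\overline{v_\nu(\tau)}\in\Bbbk v_\nu$, then all $\tau_j\in\mathfrak m$.*

*Proof.* For distinct nodes $i,j$, compute in $SL_2(R)\times SL_2(R)$ or $SL_3(R)$. If the nodes are not adjacent, then $Y_iY_j=Y_jY_i$. If they are adjacent, both $Y_iY_jY_i$ and $Y_jY_iY_j$ equal the upper unitriangular group times $\dot s_i\dot s_j\dot s_i$. In either case $x_j(r)Y_i\subseteq Y_iU$. This inclusion is trivial for $j=i$, so $UY_i\subseteq Y_iU$.

Reduced words for an element $\sigma\in W$ are connected by braid relations. Hence the product $Y_\sigma$ of the $Y_i$ along a reduced word depends only on $\sigma$, and $UY_\sigma\subseteq Y_\sigma U$. The stabilizer of $\Lambda$ is generated by the $s_i$ with $i\ne1$, and $Y_iv_0=\{v_0\}$ for these $i$. Factoring off the shortest coset representative gives $Y_\sigma v_0=Z_{\sigma\Lambda}$ for every $\sigma$. This proves (a).

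For (b), take $\sigma$ shortest with $\sigma\Lambda=\nu$. If $s_i\sigma$ were shorter than $\sigma$, then $\langle\nu,\alpha_i^\vee\rangle\le0$. The pairing would be zero, so $s_i\sigma\Lambda=\nu$, a contradiction. Thus $Y_{s_i\sigma}=Y_iY_\sigma$, and (b) follows.

For (c), work over $\Bbbk$. Write $v_\nu(\tau)=x_i(\tau_1)\dot s_iv'$, where $i=i_1$ and $v'$ is given by the rest of the word. Put $\nu'=s_i\nu$ and $m=\langle\nu',\alpha_i^\vee\rangle>0$. Moving the elements $\dot s$ to the right expresses $v'$ as a product of positive root elements applied to $\pm v_{\nu'}$. So $v'$ is $\pm v_{\nu'}$ plus terms of higher weight, none of which lies in $\nu'+\mathbb Z\alpha_i$.

The component of $v_\nu(\tau)$ of weight $\nu'$ is therefore $\pm\tau_1^mv_{\nu'}$. Hence $\tau_1=0$ and $v'\in\Bbbk v_{\nu'}$. Conclude by induction on $\ell$. ∎

By Lemma 5.1(c), it suffices to show that every $I\in\mathcal L(R)$ with decoration $\nu=(\lambda;\mu)$ has a frame of weight $\nu$ in $Z_\nu$. We use induction on height, starting with $v_0$.

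Choose a descending link $I\sim_{\mathfrak a}J$. The decoration of $J$ is $\nu'=(\chi\nu)^+$. By induction, $J$ has a frame $v'\in Z_{\nu'}$ of weight $\nu'$. Apply Lemma 3.1(b) to $v'$ and $\mathfrak a$, taking $\pi$ to be the product of the $\dot s_i$ along a reduced word. Since $\nu'$ is sorted, each successive reflection meets the hypothesis of Lemma 5.1(b). Thus $\chi g'\pi gv'$ is a frame of $I$ that has weight $\chi\pi\nu'$ and lies in $Z_{\chi\pi\nu'}$.

By Theorem A, this weight is a rearrangement of $\nu$. Its second sequence is nonincreasing, and so are the first $c$ entries of its first sequence. The rest of its first sequence is the second partition of $\nu'$, namely $(\lambda_{c+1},\lambda_{c+2},\dots)$. So $\chi\pi\nu'=\nu$. This proves B(1). ∎

### 5.2. Change of rings

If $I$ is licci, the image in $V_S$ of a frame of $I$ is a frame of $IS$ of the same weight. So $IS$ is licci, and its weightings are obtained from those of $I$ by extending the residue field.

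Conversely, suppose $IS$ is licci. We use induction on the height of its decoration. Fix a sorted frame of $IS$, with subspace $C\subseteq\overline{IS}$ as in Section 4. By (L3), minimal generators of $I$ give a basis of $\overline{IS}$. Some $c$ of them span a complement of $C$.

By (L4), we may change these $c$ generators by elements of $\mathfrak mI$ so that they form a regular sequence on both rings. Let $\mathfrak a$ be the ideal they generate, and put $J=\mathfrak a:I$. If $J=R$, then $I=\mathfrak a$ is licci. Otherwise $J$ is perfect of grade $c$, and $JS=\mathfrak aS:IS$ is a descending link of $IS$. By induction $J$ is licci, and hence so is $I$. This proves B(2). ∎

### 5.3. Common deformations

Let $(S,\tilde I)$ be a deformation of $(R,I)$, with $I$ licci. Then $\operatorname{pd}_SS/\tilde I=\operatorname{pd}_RR/I=c$. A regular sequence in $I$ lifts to a regular sequence in $\tilde I$, so $\tilde I$ is perfect of grade $c$. By B(2), it is licci with the same decoration as $I$. So ideals with a common deformation have the same decoration.

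Conversely, let $I\subset R$ and $I'\subset R'$ have decoration $\nu$. By B(1), they are obtained from $I_\nu$ by substitutions $T\mapsto\tau$ and $T\mapsto\tau'$. If $R=R'$, put $S=R[T]_{(\mathfrak m,T)}$. If $R=K[[x]]$ and $R'=K[[x']]$, put $S=K[[x,x',T]]$.

In both cases $S$ surjects onto $R$ and $R'$, with kernels generated by regular sequences, and $\tilde I=I_\nu S$ maps onto $I$ and $I'$. Lifting a regular sequence again gives $\operatorname{grade}\tilde I\ge c$. So $v_\nu(T)$ is a frame over $S$, and $\tilde I$ is perfect of grade $c$. By (L3),
$$\operatorname{Tor}_1^S(S/\tilde I,R)=\operatorname{Tor}_1^S(S/\tilde I,R')=0.$$
Hence both sequences are regular on $S/\tilde I$, and $(S,\tilde I)$ is a common deformation. This proves B(3). The statement about graphs follows from B(3), A(2) and A(3). ∎

## 6. Proof of Theorem C

### 6.1. Finiteness

A decoration has at most $c+d$ parts in $\lambda$ and at most $t$ parts in $\mu$ exactly when its coefficients $n_i$ are supported on $\Gamma_{d,t}$. Let $W_{d,t}$ be the Weyl group of that diagram. The extremal weights with this support form the orbit $W_{d,t}\Lambda$, because a reflection that lowers height belongs to a node in the support. Each decoration has finitely many rearrangements in this orbit. So the number of classes is finite exactly when the orbit is finite.

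If $\Gamma_{d,t}$ is of finite type, the orbit is finite. Conversely, suppose it is finite, and take $\nu=\Lambda-\sum n_i\alpha_i$ of greatest height in it. Then $\langle\nu,\alpha_i^\vee\rangle\le0$ for all nodes of $\Gamma_{d,t}$. The Cartan matrix $\mathsf A$ therefore satisfies $\mathsf An\ge0$ and $\mathsf An\ne0$, with $n\ge0$. This forces finite type [Kac, Theorem 4.3].

Finally, $\Gamma_{d,t}$ is the diagram $T_{c-1,d+1,t+1}$, which has finite type exactly under the stated inequality. ∎

### 6.2. Sums of links

Choose a frame $v$ of $I$ whose first $c$ coordinates generate the linking ideal. Write its weight, possibly unsorted, as $\nu=(\lambda;\mu)$. By (6) and Proposition 3.2(c),
$$I+J=\bigl(f_i(v),\ \gamma_j(v)^{[c]}\ :\ i,j\ge1\bigr).$$
The integer $p$ in (4) is $\kappa(J)-\kappa(I)\ge0$. Choose $d,t\geq1$ so that $v$ is obtained from $v_0$ using only nodes of $\Gamma_{d,t}$, and set $n=c+d$.

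Use primes for the objects of Section 2.2 with $c+1$ in place of $c$. For weights supported on $\Gamma_{d,t}$, define
$$\iota(\lambda;\mu)=(\lambda_1,\dots,\lambda_n,\mu_1,\dots,\mu_t;\ |\mu|\varepsilon_1).$$
Define $\beta_i$ by $\iota(\eta-\alpha_i)=\iota(\eta)-\beta_i$. For $i\ne z_1$, $\beta_i$ is a simple root of the primed long chain. The root $\beta_{z_1}$ is the positive real root obtained from $\alpha'_{z_1}$ by transposing positions $c$ and $n+1$. The pairing formulas of Section 2.2 show that the $\beta_i$ have the Cartan matrix of $\Gamma_{d,t}$, and that $\langle\Lambda',\beta_i^\vee\rangle=\delta_{i,1}$.

Take Chevalley generators as root vectors for $\pm\beta_i$, conjugating by a signed transposition when $i=z_1$. All roots of $\mathfrak g'$ have squared length at most $2$. So for $i\ne j$, neither $\beta_i-\beta_j$ nor $\beta_j+(1-\langle\beta_j,\beta_i^\vee\rangle)\beta_i$ is a root. The chosen vectors therefore satisfy the Chevalley–Serre relations of $\Gamma_{d,t}$.

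They generate from $v_0'$ an integrable highest weight module, which is irreducible [Kac, Theorem 9.11 and Corollary 10.4]. We obtain a map $\iota$ from the $\Gamma_{d,t}$-part of $V$ to $V'$. It is defined over $\mathbb Z$, acts on weights as above, and intertwines the $x_{\pm i}(r)$ with elements of $E'(R)$. Using the $\dot s_i$, we see that $\iota(v_\eta)=\pm v'_{\iota\eta}$ for extremal $\eta$.

Now put
$$v'=x'_{z_1}(1)\,\iota(v)\in E'(R)v_0'.$$
By (3), applied with $c+1$,
$$\langle\iota\nu,\alpha_{z_1}'^{\vee}\rangle=\Bigl(\sum_{i>c}\lambda_i+k\Bigr)-2k=p\ge0.$$
So $x'_{z_1}(1)$ fixes $v'_{\iota\nu}$, and $\overline{v'}\in\Bbbk^\times v'_{\iota\nu}$.

The coordinate $f_i(v')$ receives contributions only from components of $\iota(v)$ of weight
$$(\varepsilon_i+m(\varepsilon_1+\dots+\varepsilon_c);\ m\varepsilon_1),\qquad m\ge0 .$$
In any weight of $\iota(v)$, the entries after position $n$ sum to the level. Thus $m=0$ if $i\le n$, and $m=1$ if $i>n$. Consequently
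$$f_i(v')=\pm f_i(v)\quad(i\le n),\qquad f_{n+j}(v')=\pm\gamma_j(v)^{[c]}.$$
So $I(v')=I+J$, which has grade at least $c+1$. Hence $v'$ is a frame of weight $\iota\nu$. Proposition 3.2 and Theorem A, applied with $c+1$, finish the proof. ∎

### 6.3. The degree identity

By B(2), we may assume the field $K$ is infinite. For the induction, allow the variables to have arbitrary integer degrees, and localize at the ideal of all variables.

The grading gives an action of $K^\times$ by automorphisms preserving $I$. By the uniqueness in Theorem A, it preserves both filtrations, so their steps are graded subspaces. Choose homogeneous bases of $\overline I$ and $\overline\omega_I$ that split the filtrations. Let the first be represented by $f_i$, of degree $a_i$ and weight $\lambda_i$. Let the second have degrees $-b_j$ and weights $\mu_j$. The number
$$\Delta(I)=\sum\lambda_ia_i-\sum\mu_jb_j$$
depends only on the two filtered graded spaces. It is unchanged by adjoining variables, and it is zero for the unit ideal. We show $\Delta(I)=0$ by induction on the height of $\nu=\mathcal S(I)$.

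Adjoin variables $T_{ij}$ of degree $a_i-a_j$, for $i\le c$, and set $q_i=f_i+\sum_jT_{ij}f_j$. These elements are homogeneous. They form a regular sequence in the localization, because by (L4) they specialize to one when the $T_{ij}$ are sent to suitable elements of $\mathfrak m$. The homogeneous link $J=(q_1,\dots,q_c):I$ has decoration $(\chi\nu)^+$ by A(2). So $\Delta(J)=0$ by induction.

Put $s=a_1+\dots+a_c$ and $k=|\mu|$. The surjections $\overline J\to\overline\omega_I$ and $\overline I\to\overline\omega_J$ lower degrees by $s$. Their kernels are spanned by the $q_i$. Compatibility of the weightings gives
$$
\begin{aligned}
\Delta(J)&=\sum_{i\le c}(\lambda_i+p)a_i+\sum_j\mu_j(s-b_j)-\sum_{i>c}\lambda_i(s-a_i)\\
&=\Delta(I)+s\Bigl(p+k-\sum_{i>c}\lambda_i\Bigr)=\Delta(I).
\end{aligned}
$$
Hence $\Delta(I)=0$. ∎
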